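\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\meas}{meas}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf{1}}

\title{Chowla's cosine problem with arbitrary bounded coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The recent polynomial bounds for Chowla's cosine problem require the coefficients to come from a fixed finite set. We remove this restriction: a sum of $n$ cosines with distinct positive integer frequencies, arbitrary phases, and amplitudes in $[1,C]$ takes a value at most $-\frac14 n^{c/C^8}$, where $c>0$ is absolute. This gives a polynomial bound in a problem of Ruzsa, where the best known bound was logarithmic even for coefficients in $[0.99,1.01]$. The polynomial dependence on $C$ in the exponent cannot be avoided.

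We also show that if $a_1,\dots,a_n$ are distinct positive integers and $n$ is large, then the Erd\H{o}s--Szekeres product $\prod_i|1-z^{a_i}|$ is at least $\exp(\exp(c(\log n)^{1/17}))$ somewhere on the unit circle.
\end{abstract}

\section{Introduction}

The \emph{surplus} of a graph with $m$ edges is the amount by which its largest cut exceeds $m/2$. Building on work of Zhang \cite{Zhang}, Jin, Milojevi\'c and Tomon \cite{JMT} showed that graphs of very small surplus contain very large cliques. The four authors \cite{JMTZ} then proved the corresponding statement for graphs whose smallest eigenvalue is small in absolute value, and Yip \cite{Yip} sharpened the exponents. Applied to Cayley graphs, this theory gives a polynomial bound in Chowla's cosine problem.

The theory rests on the identity $M\circ M=M$, where $M$ is the adjacency matrix and $\circ$ is the entrywise product. The identity fails once the edges carry weights, however close to $1$ they are. Do the conclusions survive? We show that for cosine sums they do: all that matters is that the nonzero coefficients have comparable sizes.

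\subsection{Cosine sums with bounded coefficients}

Chowla \cite{Chowla} asked how negative the minimum of $\sum_{a\in A}\cos(2\pi ax)$ must be when $A$ is a set of $n$ positive integers. The solution of Littlewood's $L^1$ problem by Konyagin \cite{Konyagin} and by McGehee, Pigno and Smith \cite{MPS} shows that it is at most $-\Omega(\log n)$. Bourgain \cite{Bourgain86} passed the logarithmic barrier, and Ruzsa \cite{Ruzsa} reached $-\exp(\Omega(\sqrt{\log n}))$. Polynomial bounds were found independently in \cite{JMTZ} and by Bedert \cite{BedertCos}. Bedert's exponent is $1/5-o(1)$, and a preprint of Shankar \cite{Shankar} gives $1/4$.

Much less is known for general coefficients. Bedert \cite[Theorem 1.2]{BedertCos} proved a polynomial bound when the coefficients belong to a fixed finite set $S$, with an exponent depending on $S$. Ruzsa asked what happens for coefficients in the interval $[0.99,1.01]$. As recorded in \cite{BedertCos}, the best bound for this question was still the logarithmic one. We obtain a polynomial bound for every bounded range.

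\begin{theorem}\label{thm:cos}
There is an absolute constant $c>0$ with the following property. Let $C\geq1$, let $A$ be a set of $n\geq 1$ positive integers, and for $a\in A$ let $w_a,\theta_a$ be real numbers with $1\leq|w_a|\leq C$. Then
\[\min_x\sum_{a\in A}w_a\cos(2\pi ax+\theta_a)\leq-\tfrac14\,n^{c/C^8}.\]
\end{theorem}

The bound exceeds every power of $\log n$ as long as $C\leq(\log n)^{1/8-\eps}$. On the other hand, Belov and Konyagin \cite{BK} constructed sums of $n$ cosines with positive integer coefficients of size $O(\log^3n)$ and minimum at least $-O(\log^3n)$; see the discussion in \cite{BedertCos}. Hence the number $8$ cannot be replaced by anything below $1/3$, and the smallest range of coefficients which permits a polylogarithmic minimum is $C=(\log n)^{\Theta(1)}$.

In terms of cuts, Theorem \ref{thm:cos} reads as follows.

\begin{corollary}
Let $A$ be a set of $n\geq1$ positive integers, let $w_a\in[1,C]$ for $a\in A$, and let $q$ be sufficiently large in terms of $A$ and $C$. Join each $v\in\bZ/q\bZ$ to $v+a$ by an edge of weight $w_a$, for every $a\in A$. If $W$ is the total weight, then this graph has a cut of weight at least $W/2+qn^{c/C^8}/32$.
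\end{corollary}

Indeed, $y_v=\cos(2\pi\xi v/q)$ is an eigenvector with eigenvalue $\lambda=2\sum_aw_a\cos(2\pi a\xi/q)$, and $\lambda\leq-\frac14n^{c/C^8}$ for a suitable $\xi$. Give the vertices independent random signs with expectations $y_v$. The resulting cut has expected weight $W/2-\lambda\|y\|_2^2/4$, and $\|y\|_2^2\geq q/2$.

\subsection{Majorants with bounded Fourier coefficients}

Theorem \ref{thm:cos} is a special case of a result which makes no one-sided assumption. Let $\bT=\mathbb{R}/\bZ$ and $e(x)=e^{2\pi ix}$. For $f:\bZ\to\bC$ write $\wh f(x)=\sum_kf(k)e(kx)$, and for $G\in L^1(\bT)$ write $\wh G(k)=\int G(x)e(-kx)\,dx$. Call $G$ a \emph{$(K,C)$-majorant} if
\[G\geq0,\qquad\int G\leq K,\qquad|\wh G(k)|\leq C\ \text{ for every }k\neq0.\]

\begin{theorem}\label{thm:main}
Let $K\geq2$ and $C\geq1$. Suppose that $f:\bZ\to\bC$ has exactly $n$ nonzero values, each of absolute value at least $1$. If $|\wh f|\leq G$ almost everywhere for some $(K,C)$-majorant $G$, then
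\[n\leq K^{O(C^8)}.\]
\end{theorem}

The choice $G=|\wh f|$ and $C=K$ is the setting of Littlewood's problem, while Chowla's problem corresponds to $C=1$. The indicator function of an interval has a majorant with $K=C=O(\log n)$, so the exponent has to be at least of order $C/\log C$.

Let us describe the proof. We construct $J=O(C^4)$ test functions $\Phi_1,\dots,\Phi_J$ and estimate the integral of $\min\{1,\sum_j|\wh{\Phi_j}|\}$ against a majorant in two ways. The argument of McGehee, Pigno and Smith \cite{MPS}, which uses the order of $\bZ$, shows that the integral is $\Omega(J)$. For the upper bound, we dominate each $|\wh{\Phi_j}|$ by an autocorrelation. This idea is taken from Bedert \cite{BedertCos}, and by itself it only gives $O(C^2J)$. Our main new ingredient merges the $J$ autocorrelations into a single one at a loss of only $O(\sqrt J)$, which gives $O(C^2\sqrt J)$. Merging is useful only if the supports involved have a small sumset. We arrange this by building all the test functions from one pair of approximate groups, one in $\bZ$ and one in $\bT$.

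We make no attempt to optimize $c$, and we do not improve the known exponents for $0/1$ coefficients. The proof uses translation invariance, so it does not cover weighted graphs in general.

\subsection{The products of Erd\H{o}s and Szekeres}

Erd\H{o}s and Szekeres \cite{ES} asked how small
\[\Pi(a_1,\dots,a_n)=\max_{|z|=1}\prod_{i=1}^n|1-z^{a_i}|\]
can be for positive integers $a_1,\dots,a_n$, and they proved that it is at least $\sqrt{2n}$. If repetitions are allowed, it can be as small as $\exp(O(\log^4n))$ \cite{BK}. Bourgain and Chang \cite{BC} studied distinct exponents. They constructed examples with $\Pi\leq\exp(n^{1/2+o(1)})$, and proved strong lower bounds for sets which fill almost all of an initial interval or contain a large dissociated subset. To our knowledge, no superpolynomial lower bound was known for all sets.

\begin{theorem}\label{thm:ES}
There is $c>0$ such that for all sufficiently large $n$ and all distinct positive integers $a_1,\dots,a_n$,
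\[\log\Pi(a_1,\dots,a_n)\geq\exp\big(c(\log n)^{1/17}\big).\]
\end{theorem}

In particular, the case of distinct exponents behaves differently from the unrestricted problem.

After collecting standard tools in Section \ref{sect:prelim}, we prove the upper and lower bounds for the integral in Sections \ref{sect:upper} and \ref{sect:lower}. Theorems \ref{thm:main} and \ref{thm:cos} are proved in Section \ref{sect:construct}, and Theorem \ref{thm:ES} in Section \ref{sect:ES}.

\section{Preliminaries}\label{sect:prelim}

All implied constants are absolute. Norms on $\bZ$ use counting measure, and norms on $\bT$ use the Lebesgue measure $\meas$. For a function $u$ on $\bT$, put $\wt u(x)=u(-x)$. The \emph{autocorrelation} of a nonnegative $h\in L^2(\bT)$ is the even function
\[(h*\wt h)(x)=\int h(y)h(y+x)\,dy.\]
We write $\one_{\leq\tau}$ for the indicator of $\{k\in\bZ:k\leq\tau\}$. Recall that $\wh{fg}=\wh f*\wh g$ and $\|f\|_\infty\leq\|\wh f\|_1$.

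The bound on the Fourier coefficients of a majorant enters only through the following inequality.

\begin{lemma}\label{lemma:bilinear}
If $G$ is a $(K,C)$-majorant and $u,v\in L^2(\bT)$ are nonnegative, then
\[\int G\cdot(u*v)\leq C\|u\|_2\|v\|_2+K\|u\|_1\|v\|_1.\]
\end{lemma}
\begin{proof}
The Fourier series of $u*v$ converges absolutely, so the integral equals $\sum_k\wh G(-k)\wh u(k)\wh v(k)$. The term $k=0$ is at most $K\|u\|_1\|v\|_1$. For the other terms use Cauchy--Schwarz and Parseval.
\end{proof}

Next, cutting a function off at a half-line is cheap.

\begin{lemma}\label{lemma:cut}
If $g:\bZ\to\bC$ has at most $n$ nonzero values and $\tau\in\bZ$, then $\|\wh{g\one_{\leq\tau}}\|_1=O(\|\wh g\|_1\log(n+2))$.
\end{lemma}
\begin{proof}
Let $P=\wh{g\one_{\leq\tau}}$. Kolmogorov's weak-type inequality for the conjugate function (see \cite[Chapter III]{Katznelson}) gives $\meas\{|P|>s\}=O(\|\wh g\|_1/s)$ for all $s>0$. Also $|P|\leq n\|\wh g\|_1$. Integrate over $s$, using the trivial bound $1$ for $s\leq\|\wh g\|_1$.
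\end{proof}

For a finite subset $S$ of an abelian group, $\mathsf E(S)$ is the number of solutions of $s_1+s_2=s_3+s_4$ in $S$, and $iS$ is the $i$-fold sumset. We use the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality in the following forms; see \cite{TV}.

\begin{lemma}\label{lemma:BSG}
Let $S$ be a finite nonempty subset of an abelian group, and let $M\geq2$.
\begin{itemize}
\item[(i)] If $\mathsf E(S)\geq|S|^3/M$, then some $S'\subset S$ satisfies $|S'|\geq M^{-O(1)}|S|$ and $|S'-S'|\leq M^{O(1)}|S'|$.
\item[(ii)] If $|S-S|\leq M|S|$, then $|iS-jS|\leq M^{i+j}|S|$ for all integers $i,j\geq0$.
\end{itemize}
\end{lemma}

\section{Sums of autocorrelations}\label{sect:upper}

Applying Lemma \ref{lemma:bilinear} to $J$ autocorrelations separately gives a bound linear in $J$. In this section we show that truncating their sum at $1$ reduces this to $\sqrt J$.

\begin{lemma}\label{lemma:upper}
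Let $G$ be a $(K,C)$-majorant with $C\geq1$. Let $E_1,\dots,E_J\subset\bT$ be nonempty compact sets with $\meas(E_1+\dots+E_J)\leq1/K$. If $h_j\geq0$ vanishes outside $E_j$ and $\|h_j\|_2\leq1$ for each $j$, then
\[\int G\cdot\min\Big\{1,\sum_{j=1}^Jh_j*\wt{h_j}\Big\}\leq32C\sqrt J.\]
\end{lemma}

To prove it, we regard the $h_j^2$ as densities of independent random variables and pass to the density of their sum. The autocorrelation is then the Hellinger affinity between a random variable and its translate. The first step of the next proof is the classical fact that affinity cannot decrease when a map is applied.

\begin{lemma}\label{lemma:merge}
Let $h_1,\dots,h_J\geq0$ be functions on $\bT$ with $\|h_j\|_2=1$, and let $h=(h_1^2*\dots*h_J^2)^{1/2}$. Then everywhere on $\bT$,
\[h*\wt h\geq\frac1{16\sqrt J}\min\Big\{1,\sum_{j=1}^Jh_j*\wt{h_j}\Big\}.\]
\end{lemma}
\begin{proof}
Fix $x$, and put $\alpha_j=(h_j*\wt{h_j})(x)$ and $\sigma=\sum_j\alpha_j$. On $\bT^J$ define $H(y)=\prod_jh_j(y_j)$, and let $H_j(y)$ be obtained from $H(y)$ by replacing $y_j$ with $y_j+x$. For almost every $z$, the integral of $H^2$ over the fibre $y_1+\dots+y_J=z$ is $h(z)^2$, and the integral of each $H_j^2$ is $h(z+x)^2$. Applying Cauchy--Schwarz on each fibre gives
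\[(h*\wt h)(x)\geq\int_{\bT^J}H\cdot\Big(\frac1J\sum_jH_j^2\Big)^{1/2}\geq\frac1{\sqrt J}\int_{\bT^J}H\cdot\max_jH_j.\]
It remains to show that the last integral is at least $\min\{1,\sigma\}/16$. As $\int HH_j=\alpha_j$, this is clear if some $\alpha_j\geq1/4$. Otherwise there is a set $I$ of indices with
\[\min\{\sigma,1/4\}\leq\sum_{j\in I}\alpha_j\leq1/2.\]
Let
\[B_j=\{y\in\bT:h_j(y+x)\geq h_j(y)\},\qquad b_j=\int_{B_j}h_j(y)h_j(y+x)\,dy.\]
After a change of variable, the quantity $b_j$ defined with $-x$ in place of $x$ is the integral of the same function over $\{h_j(y+x)\leq h_j(y)\}$. The two quantities therefore add up to at least $\alpha_j$. Since autocorrelations are even, we are free to replace $x$ by $-x$, so we may assume that $\sum_{j\in I}b_j\geq\frac12\sum_{j\in I}\alpha_j$.

For $j\in I$, let $F_j$ be the set of $y\in\bT^J$ with $y_j\in B_j$ and $y_i\notin B_i$ for all $i\in I\setminus\{j\}$. These sets are disjoint. The definition of $B_i$ gives $\int_{B_i}h_i^2\leq b_i\leq\alpha_i$, so
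\[\int_{F_j}HH_j=b_j\prod_{i\in I\setminus\{j\}}\Big(1-\int_{B_i}h_i^2\Big)\geq b_j\Big(1-\sum_{i\in I}\alpha_i\Big)\geq\frac{b_j}2.\]
Summing over $j\in I$ gives $\int H\max_jH_j\geq\frac14\min\{\sigma,1/4\}\geq\frac1{16}\min\{1,\sigma\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:upper}]
Discarding zero functions and scaling up the others, we may assume that $\|h_j\|_2=1$ for all $j$. The function $h$ of Lemma \ref{lemma:merge} has $\|h\|_2=1$ and vanishes outside $E_1+\dots+E_J$. Thus $\|h\|_1^2\leq1/K$ by Cauchy--Schwarz, and Lemma \ref{lemma:bilinear} gives $\int G\cdot(h*\wt h)\leq C+1\leq2C$. Now apply Lemma \ref{lemma:merge}.
\end{proof}

\section{Test functions supported on half-lines}\label{sect:lower}

The lower bound comes from the damping argument of McGehee, Pigno and Smith \cite{MPS}. We need two small changes to it. Each test function is paired with its own function $g_j$, and we keep a pointwise estimate in place of a uniform one.

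\begin{lemma}\label{lemma:lower}
Let $G\in L^1(\bT)$. For $1\leq j\leq J$, let $g_j,\Phi_j:\bZ\to\bC$ be finitely supported and let $\tau_j\in\bZ$. Suppose that
\begin{itemize}
\item[(i)] $|\wh{g_j}|\leq G$ almost everywhere;
\item[(ii)] $\Phi_j(k)=0$ for $k>\tau_j$, $\|\Phi_j\|_1\leq1$, and $|\sum_kg_j(k)\overline{\Phi_j(k)}|\geq1$;
\item[(iii)] $\|g_j\one_{\leq\tau_j}\|_2\|\Phi_i\|_2\leq1/(4J)$ whenever $j<i$.
\end{itemize}
Then
\[\int G\cdot\min\Big\{1,\sum_{j=1}^J|\wh{\Phi_j}|\Big\}\geq\frac J4.\]
\end{lemma}
\begin{proof}
Let $u_j=|\wh{\Phi_j}|$, so $0\leq u_j\leq1$. This function is Lipschitz, hence its Fourier series converges absolutely. Put
\[\psi_j(x)=\wh{u_j}(0)+2\sum_{k<0}\wh{u_j}(k)e(kx),\qquad D_j=\exp\Big(-\sum_{i>j}\psi_i\Big).\]
Then $\operatorname{Re}\psi_j=u_j$ and $\|\psi_j\|_2\leq\sqrt2\|\Phi_j\|_2$, and $D_j$ has no positive frequencies. Since $|1-e^{-z}|\leq|z|$ when $\operatorname{Re}z\geq0$, we have $\|1-D_j\|_2\leq\sqrt2\sum_{i>j}\|\Phi_i\|_2$.

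All frequencies of $\wh{\Phi_j}(1-D_j)$ are at most $\tau_j$. By Parseval and (iii),
\[\Big|\int\wh{g_j}\,\overline{\wh{\Phi_j}(1-D_j)}\Big|\leq\|g_j\one_{\leq\tau_j}\|_2\|1-D_j\|_2\leq\frac12.\]
Together with (i) and (ii), this gives
\[\int Gu_j|D_j|\geq\Big|\int\wh{g_j}\,\overline{\wh{\Phi_j}D_j}\Big|\geq\frac12.\]
Finally, $u\leq2(1-e^{-u})$ for $u\in[0,1]$, so telescoping yields
\[\sum_ju_j|D_j|\leq2\sum_j(1-e^{-u_j})e^{-\sum_{i>j}u_i}=2\big(1-e^{-\sum_ju_j}\big)\leq2\min\Big\{1,\sum_ju_j\Big\}.\]
Multiply by $G$ and integrate.
\end{proof}

\section{Constructing the test functions}\label{sect:construct}

In this section, we prove Theorem \ref{thm:main}. Until its proof is complete, $f,G,K,C$ and $n\geq1$ are as in that theorem, and $A$ is the support of $f$. Since $|\wh G(k)|\leq K$ for all $k$, we may assume that $C\leq K$. Note also that $\|f\|_\infty\leq\|\wh f\|_1\leq K$. Set
\[L=K\log(n+2)\geq2,\qquad G_2=G*\wt G,\qquad\eps=\frac1{100C^2}.\]
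Then $G_2$ is a $(K^2,C^2)$-majorant and $1/\eps\leq L^{O(1)}$.

Here is the plan. We first find a large set $X\subset A$ of small doubling, and a set $V\subset\bT$ of small doubling on which $\wh{\one_X}$ is large. The leftmost elements of $A$ need not have anything to do with $X$, so initial segments of $A$ are not suitable supports for the test functions. We use initial segments of $A\cap(A+t)$, for suitable shifts $t$. Such intersections go back to the work of Roth \cite{Roth}, Bourgain \cite{Bourgain86} and Ruzsa \cite{Ruzsa}. We then multiply by a weight whose Fourier transform is supported on $V$, which makes the Fourier transforms at all scales concentrate on few translates of $V-V$.

\begin{lemma}\label{lemma:groups}
There are a set $X\subset A$, a compact set $V\subset\bT$ and a function $\omega\in\ell^2(\bZ)$ such that
\begin{itemize}
\item[(i)] $|X|\geq n/L^{O(1)}$ and $|X-X|\leq L^{O(1)}|X|$;
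\item[(ii)] $\meas(V)\geq L^{-O(1)}/n$, and $\meas(jV-jV)\leq L^{O(j)}/n$ for every $j\geq1$;
\item[(iii)] $|\wh\omega|=\one_V/\meas(V)$, $\|\omega\|_\infty\leq1$, and $\sum_{k\in X}|\omega(k)|^2\geq n/L^{O(1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
By H\"older's inequality,
\[n^3\leq\|\wh f\|_2^6\leq\|\wh f\|_1^2\|\wh f\|_4^4\leq K^6\,\mathsf E(A).\]
Lemma \ref{lemma:BSG} gives a set $X$ satisfying (i). Let $M=|X-X|/|X|$ and $\delta=(2M)^{-1/2}$. By Cauchy--Schwarz, $\mathsf E(X)\geq|X|^3/M$.

Take an integer $p$ which is sufficiently large in terms of $X$, and let
\[S=\{s\in\bZ/p\bZ:|\wh{\one_X}(s/p)|\geq\delta|X|\}.\]
The averages of $|\wh{\one_X}(s/p)|^2$ and $|\wh{\one_X}(s/p)|^4$ over $\bZ/p\bZ$ are $|X|$ and $\mathsf E(X)$. Points outside $S$ contribute at most $\delta^2|X|^3\leq\mathsf E(X)/2$ to the second average. It follows that
\[\frac p{2M|X|}\leq|S|\leq\frac{2Mp}{|X|}.\]
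Like every large spectrum (cf.\ \cite{Shkredov}), $S$ has large energy. Indeed, choose numbers $\zeta_s$ of modulus $1$ with $\zeta_s\wh{\one_X}(s/p)\geq0$. Then by H\"older's inequality,
\[\delta|X||S|\leq\sum_{k\in X}\Big|\sum_{s\in S}\zeta_se(ks/p)\Big|\leq|X|^{3/4}\big(p\,\mathsf E(S)\big)^{1/4},\]
so $\mathsf E(S)\geq\delta^4|X||S|^4/p\geq|S|^3/(8M^3)$. Lemma \ref{lemma:BSG} now gives $S'\subset S$ with $|S'|\geq|S|/L^{O(1)}$ and $|jS'-jS'|\leq L^{O(j)}|S'|$ for every $j\geq1$. Let $V=\bigcup_{s\in S'}[s/p,(s+1)/p]$. Then $\meas(V)=|S'|/p$ and $\meas(jV-jV)\leq2j|jS'-jS'|/p$, which proves (ii).

As $p$ is large, $|\wh{\one_X}|\geq\delta|X|/2$ throughout $V$. Define
\[\omega(k)=\frac1{\meas(V)}\int_V\frac{\wh{\one_X}(x)}{|\wh{\one_X}(x)|}\,e(-kx)\,dx.\]
The first two assertions of (iii) are immediate. Moreover, $\sum_{k\in X}\omega(k)$ is the average of $|\wh{\one_X}|$ over $V$, so Cauchy--Schwarz gives $\sum_{k\in X}|\omega(k)|^2\geq\delta^2|X|/4$.
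\end{proof}

Fix $X,V$ and $\omega$. Next we find an initial segment at any prescribed scale. It is important that the losses do not depend on the scale.

\begin{lemma}\label{lemma:segment}
For every integer $1\leq N\leq|X|$ there are $t,\tau\in\bZ$ such that $I=\{k\in A\cap(A+t):k\leq\tau\}$ satisfies
\[|I|\leq L^{O(1)}N\qquad\text{and}\qquad\sum_{k\in I}|\omega(k-t)|^2\geq N/L^{O(1)}.\]
\end{lemma}
\begin{proof}
Write $A_\tau=\{k\in A:k\leq\tau\}$. Let $\tau$ be the smallest integer for which some translate $u+X$ contains $N$ elements of $A_\tau$. It exists because $X\subset A$. By minimality, every translate of $X$ contains at most $N$ elements of $A_\tau$. Put $B=A_\tau\cap(u+X)$ and $T=u+X-X$, and choose $t\in T$ uniformly at random.

Fix $a\in A$. Every element of $a+T$ lies in $z+X$ for $|X|$ values of $z\in a+u+X-2X$. Hence
\[|A_\tau\cap(a+T)|\leq N|X-2X|/|X|\leq L^{O(1)}N\]
by Lemma \ref{lemma:BSG}(ii). Therefore
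\[\mathbb E|I|=\frac1{|T|}\sum_{a\in A}|A_\tau\cap(a+T)|\leq L^{O(1)}N.\]

Now let $m(t)$ be the sum of $|\omega(k-t)|^2$ over those $k\in B$ with $k-t\in X$. All such $k$ belong to $I$. Since $k-X\subset T$ for every $k\in B$,
\[\mathbb E\,m(t)=\frac N{|T|}\sum_{k\in X}|\omega(k)|^2\geq N/L^{O(1)}.\]
As $m(t)\leq N$, we have $m(t)\geq N/L^{O(1)}$ with probability at least $L^{-O(1)}$. By Markov's inequality, one of these values of $t$ also satisfies $|I|\leq L^{O(1)}N$.
\end{proof}

We now turn each segment into a test function.

\begin{lemma}\label{lemma:test}
There is $1\leq\Lambda\leq L^{O(1)}$ such that the following holds for every integer $1\leq N\leq|X|$. There are finitely supported $g,\Phi:\bZ\to\bC$, an integer $\tau$, a nonnegative $U\in L^2(\bT)$ and a nonempty finite set $Z\subset\bT$ for which
\begin{itemize}
\item[(i)] $|\wh g|\leq G_2$ almost everywhere, $\Phi(k)=0$ for $k>\tau$, $\|\Phi\|_1\leq1$, and $\sum_kg(k)\overline{\Phi(k)}\geq1$;
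\item[(ii)] $\|g\one_{\leq\tau}\|_2\leq\Lambda\sqrt N$ and $\|\Phi\|_2\leq\Lambda/\sqrt N$;
\item[(iii)] $|\wh\Phi|\leq U*\wt U$, $\|U\|_2\leq2$, and $\|U\|_1\leq\Lambda/\sqrt N$;
\item[(iv)] $|Z|\leq\Lambda n/N$, and the integral of $U^2$ outside $Z+V-V$ is at most $\eps^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $t,\tau$ and $I$ from Lemma \ref{lemma:segment}, and let $g(k)=f(k)\overline{f(k-t)}$. Then $|\wh g|\leq G*\wt G=G_2$. The support of $g$ is $A\cap(A+t)$, and $1\leq|g|\leq K^2$ there. Define
\[\beta_1=g\one_{\leq\tau},\qquad\beta_2=|g|^2\one_{\leq\tau},\qquad\gamma_1(k)=\beta_1(k)\omega(k-t),\qquad\gamma_2(k)=\beta_2(k)\overline{\omega(k-t)}.\]
These functions vanish outside $I$. Since $|g|\geq1$ on $I$,
\begin{equation}\label{eq:gamma}
\|\gamma_2\|_2\geq\|\gamma_1\|_2\geq\sqrt N/L^{O(1)}.
\end{equation}
Let $\Phi=\gamma_1\gamma_2/(\|\gamma_1\|_2\|\gamma_2\|_2)$. Then $\|\Phi\|_1\leq1$ by Cauchy--Schwarz. Also $g\overline{\gamma_1\gamma_2}=|\gamma_2|^2$, so $\sum_kg(k)\overline{\Phi(k)}=\|\gamma_2\|_2/\|\gamma_1\|_2\geq1$. This proves (i). For (ii), use \eqref{eq:gamma} and
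\[\|g\one_{\leq\tau}\|_2\leq K^2|I|^{1/2},\qquad\|\Phi\|_2\leq\|\gamma_2\|_\infty/\|\gamma_2\|_2\leq K^4/\|\gamma_2\|_2.\]

For $i=1,2$ put $u_i=|\wh{\gamma_i}|/\|\gamma_i\|_2$ and $w_i=|\wh{\beta_i}|/\|\gamma_i\|_2$, and let
\[U=u_1+\wt{u_2},\qquad w=w_1+\wt{w_2}.\]
Then $1\leq\|U\|_2\leq2$ and $|\wh\Phi|\leq u_1*u_2\leq U*\wt U$. The Fourier transforms of $g$ and $|g|^2$ have $L^1$ norms at most $K^2$ and $K^4$. By Lemma \ref{lemma:cut} and \eqref{eq:gamma}, we get $\|w\|_1\leq W$, where $W=L^{O(1)}/\sqrt N$. The Fourier transforms of $\omega(\cdot-t)$ and of its conjugate have absolute values $\one_V/\meas(V)$ and $\one_{-V}/\meas(V)$, respectively. Hence, for every $y$,
\begin{equation}\label{eq:smooth}
U(y)\leq\frac1{\meas(V)}\int_{y-V}w.
\end{equation}
In particular $\|U\|_1\leq W$, which proves (iii).

Let $Y=\{y:U(y)>\eps^2/W\}$. The integral of $U^2$ outside $Y$ is at most $\eps^2\|U\|_1/W\leq\eps^2$, so $Y$ is nonempty. Choose a maximal set $Z\subset Y$ such that the sets $z-V$, $z\in Z$, are pairwise disjoint. Then $Y\subset Z+V-V$. By \eqref{eq:smooth}, the integral of $w$ over each of these disjoint sets is at least $\eps^2\meas(V)/W$. Therefore
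\[|Z|\leq\frac{W^2}{\eps^2\meas(V)}\leq L^{O(1)}\frac nN,\]
which proves (iv).
\end{proof}

It remains to compare the two estimates.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $J=\lceil2^{21}C^4\rceil$ and $R=\lceil(4J\Lambda^2)^2\rceil$, both of which are at most $L^{O(1)}$.

\begin{claim}
There is an absolute constant $b$ such that $n<L^{bJ^2}$.
\end{claim}
\begin{proof}
Suppose that $n\geq L^{bJ^2}$, where $b$ is large. Then $|X|\geq R^J$. For $1\leq j\leq J$ let $N_j=\lfloor|X|/R^J\rfloor R^j$, so that
\[|X|\geq N_j\geq n/L^{O(J)}\geq25K^2\Lambda^2.\]
Apply Lemma \ref{lemma:test} with $N=N_j$ to get $g_j,\Phi_j,\tau_j,U_j$ and $Z_j$. If $j<i$, then $\|g_j\one_{\leq\tau_j}\|_2\|\Phi_i\|_2\leq\Lambda^2/\sqrt R\leq1/(4J)$. Lemma \ref{lemma:lower} therefore gives
\begin{equation}\label{eq:low}
\frac J4\leq\int G_2\cdot\min\Big\{1,\sum_j|\wh{\Phi_j}|\Big\}.
\end{equation}

Let $E_j=Z_j+V-V$, $h_j=U_j\one_{E_j}$ and $r_j=U_j-h_j$. Then $\|r_j\|_2\leq\eps$ and
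\[|\wh{\Phi_j}|\leq h_j*\wt{h_j}+h_j*\wt{r_j}+r_j*\wt{U_j}.\]
By Lemma \ref{lemma:bilinear}, the last two terms contribute little:
\[\int G_2\cdot\big(h_j*\wt{r_j}+r_j*\wt{U_j}\big)\leq2\Big(2\eps C^2+\frac{K^2\Lambda^2}{N_j}\Big)\leq\frac18.\]
Moreover $|Z_j|\leq L^{O(J)}$, so Lemma \ref{lemma:groups}(ii) gives
\[\meas(E_1+\dots+E_J)\leq\meas(JV-JV)\prod_j|Z_j|\leq\frac{L^{O(J^2)}}n\leq\frac1{K^2}.\]
We may thus apply Lemma \ref{lemma:upper} to the $(K^2,C^2)$-majorant $G_2$ and the functions $h_j/2$. Combining this with \eqref{eq:low},
\[\frac J4\leq\frac J8+\int G_2\cdot\min\Big\{1,\sum_jh_j*\wt{h_j}\Big\}\leq\frac J8+128C^2\sqrt J.\]
Hence $J\leq2^{20}C^4$, a contradiction.
\end{proof}

Put $D=bJ^2$. Then $D=O(C^8)$, so $D\leq K^{O(1)}$, and the claim says that
\[\log n<D\log K+D\log\log(n+2).\]
If the last term is at most $\frac12\log n$, then $n\leq K^{2D}$. Otherwise $\log(n+2)=O(D^2)$, so $L\leq K^{O(1)}$, and the claim gives $n\leq K^{O(D)}$.
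\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cos}]
Let $P(x)=2\sum_{a\in A}w_a\cos(2\pi ax+\theta_a)$ and $\kappa=-\min P$. The polynomial $P$ has $2n$ nonzero Fourier coefficients, all with absolute value in $[1,C]$. Since $P+\kappa$ is nonnegative with mean $\kappa$, these coefficients are at most $\kappa$ in absolute value, so $\kappa\geq1$. The function $G=P+2\kappa$ is a $(2\kappa,C)$-majorant, and $|P|\leq G$. Theorem \ref{thm:main} gives $2n\leq(2\kappa)^{O(C^8)}$. Thus $\kappa/2\geq\frac14n^{c/C^8}$ for some absolute $c>0$.
\end{proof}

\section{Products with distinct exponents}\label{sect:ES}

In this section, we prove Theorem \ref{thm:ES}. The logarithm of the product is a one-sidedly bounded cosine series, whose frequencies are all the multiples of the $a_i$. We remove the unwanted multiples with the sieve that Bourgain \cite{Bourgain97} used for sum-free sets. This produces a majorant, and the remaining task is to bound its Fourier coefficients.

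A set of integers is \emph{dissociated} if it satisfies no nontrivial linear relation with coefficients in $\{-1,0,1\}$. The following lemma is known, see \cite[Section 5]{BedertSum}; we include the short proof.

\begin{lemma}\label{lemma:dimension}
Let $B\subset\bZ$ be finite with $|B|\geq2$ and $\|\wh{\one_B}\|_1\leq K$. Then every dissociated subset of $B$ has size $O(K^2\log|B|)$.
\end{lemma}
\begin{proof}
Let $S\subset B$ be dissociated, $q=2+\log|B|$ and $1/q+1/q'=1$. Rudin's inequality \cite{Rudin} states that $\|\wh{\one_S}\|_q=O(\sqrt{q|S|})$. Also $K\geq1$, so $\|\wh{\one_B}\|_{q'}\leq K^{1/q'}|B|^{1/q}=O(K)$. By Parseval and H\"older, $|S|\leq\|\wh{\one_B}\|_{q'}\|\wh{\one_S}\|_q=O(K\sqrt{q|S|})$.
\end{proof}

Let $\sigma_0(m)$ be the number of divisors of $m$.

\begin{lemma}\label{lemma:divisors}
Let $A$ be a set of positive integers with no dissociated subset of size larger than $\Delta$, where $\Delta\geq2$. For a positive integer $k$, let $\mathcal M=\{m\in\mathbb N:k/m\in A\}$. Then $\sum_{m\in\mathcal M}\sigma_0(m)/m=O(\log^2\Delta)$.
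\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of primes which occur as the largest prime factor of an element of $\mathcal M$. For each $p\in\mathcal P$ choose such an element $m_p$. The numbers $k/m_p$ are distinct and form a dissociated subset of $A$. Indeed, in a nontrivial relation $\sum_p\xi_p/m_p=0$ with $\xi_p\in\{-1,0,1\}$, the largest $p$ with $\xi_p\neq0$ would divide the denominator of exactly one nonzero term. Hence $|\mathcal P|\leq\Delta$.

Since $\sigma_0(pm)\leq2\sigma_0(m)$, the integers with largest prime factor $p$ contribute at most
\[\frac2p\prod_{\ell\leq p,\ \ell\text{ prime}}\Big(1-\frac1\ell\Big)^{-2}=O\Big(\frac{\log^2p}p\Big),\]
by Mertens' estimates. The sum of this over all primes $p\leq\Delta^2$ is $O(\log^2\Delta)$. Each larger prime in $\mathcal P$ contributes $O(1/\Delta)$, and $m=1$ contributes at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ES}]
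Let $A=\{a_1,\dots,a_n\}$, $B=A\cup(-A)$, $F=\wh{\one_B}$ and $\kappa=\log\Pi(a_1,\dots,a_n)$. The identity $-2\log|1-e(x)|=\sum_{m\neq0}e(mx)/|m|$ holds in $L^2(\bT)$. Therefore
\[G_0(x):=2\kappa-2\sum_{a\in A}\log|1-e(ax)|=2\kappa+\sum_{m\geq1}\frac{F(mx)}m.\]
This function is nonnegative and has mean $2\kappa$, so $\kappa\geq0$.

Let $Q$ be the product of the primes up to $4n^2$, and let $\mu$ be the M\"obius function. Then
\[\sum_{d\mid Q}\frac{\mu(d)}d\big(G_0(dx)-2\kappa\big)=F(x)+\rho(x),\qquad\text{where}\quad\rho(x)=\sum_{m>1,\ (m,Q)=1}\frac{F(mx)}m.\]
Treating the $2n$ terms of $F$ separately gives $\|\rho\|_2\leq2n(\sum_{m>4n^2}m^{-2})^{1/2}\leq1$. We have $|F|\leq G$, where
\[G(x)=|\rho(x)|+\sum_{d\mid Q}\frac{G_0(dx)+2\kappa}d.\]
As $\sum_{d\mid Q}1/d=O(\log n)$, we get $\int G\leq K$ for some $K=O((\kappa+1)\log n)$, and we may take $K\geq\log n\geq 2$. By Lemma \ref{lemma:dimension}, dissociated subsets of $A$ have size $O(K^3)$. For $k\neq0$, Lemma \ref{lemma:divisors} now gives
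\[|\wh G(k)|\leq1+\sum_{\substack{d,m\geq1\\|k|/(dm)\in A}}\frac1{dm}=1+\sum_{\substack{m\geq1\\|k|/m\in A}}\frac{\sigma_0(m)}m=O(\log^2K).\]
So $G$ is a $(K,O(\log^2K))$-majorant. Theorem \ref{thm:main}, applied to $f=\one_B$, shows that $\log n=O(\log^{17}K)$. Consequently
\[\kappa+1=\Omega(K/\log n)\geq\exp\big(\Omega((\log n)^{1/17})\big)\]
for large $n$, as required.
\end{proof}

\end{document}
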